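\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\rH}{\mathrm H}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\wt}{\widetilde}
\newcommand{\prim}{\mathrm{prim}}

\begin{document}

\title[Cohomological decompositions of the diagonal]{Cohomological decompositions of the diagonal \\ for hypersurfaces of degree at least four}
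\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A very general complex quartic hypersurface of large dimension has no decomposition of the diagonal, even in cohomology. More generally, let $p$ be a prime, and let $X$ be a very general complex hypersurface of degree at least $2p$ whose dimension is large in terms of $p$. We show that if $e$ times the diagonal of $X$ decomposes in cohomology, then $p$ divides $e$. The proof degenerates $X$ to a bundle of Fermat hypersurfaces over a product of curves, and rests on a degree formula for correspondences on such bundles.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Call an integral $n$-cycle on $X\times X$ \emph{nondominant} if none of its components dominates the first factor. We study relations
\begin{equation}\label{eq:dec}
e\,[\Delta_X]=[X\times z]+[\Gamma],
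\end{equation}
where $e\in\bZ$, $z$ is a zero-cycle and $\Gamma$ is nondominant. A relation with $e=1$ is a \emph{Chow decomposition of the diagonal} if it holds modulo rational equivalence, and a \emph{cohomological decomposition} if it holds in $\rH^{2n}(X\times X,\bZ)$. One has
\[
\text{retract rational}\implies\text{Chow decomposition}\implies\text{cohomological decomposition},
\]
and Ottem \cite{Ott} has shown that the second implication cannot be reversed. We prove the following.

\begin{theorem}\label{thm:main}
For every prime $p$ there is an integer $n_0(p)$ with the following property. Let $X$ be a very general complex hypersurface of degree $d\geq 2p$ and dimension $n\geq n_0(p)$. If \eqref{eq:dec} holds in $\rH^{2n}(X\times X,\bZ)$, then $p$ divides $e$.

In particular, a very general complex hypersurface of degree $d\geq4$ and dimension $n\geq n_0(2)$ has no cohomological decomposition of the diagonal.
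\end{theorem}

So for fixed $d$ and large $n$, the integer $e$ is divisible by the product of all primes up to $d/2$. Because the statement is cohomological, it also constrains maps from varieties that are far from rational.

\begin{corollary}\label{cor:maps}
Let $X$ and $p$ be as in Theorem~\ref{thm:main}, and let $X'\dashrightarrow X$ be a dominant rational map from a smooth projective $n$-fold. If its degree is prime to $p$, then $\rH^n(X,\bQ)_{\prim}$ embeds as a Hodge structure in $\rH^n(X',\bQ)$.
\end{corollary}

We recall what is known for very general hypersurfaces. Following Koll\'ar \cite{Kol}, and using the specialization method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, Totaro \cite{Tot} excluded a Chow decomposition for $d\geq2\lceil (n+2)/3\rceil$. Schreieder \cite{Sch19} did so for $d\geq\log_2n+2$ and $n\geq 3$. Hotchkiss \cite{Hot} obtained the first bound independent of $n$, namely $d\geq5$. It was lowered to $d\geq4$ by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ}, and quartics in characteristic $2$ were treated by Liang and Xu \cite{LX}. The least $e>0$ for which \eqref{eq:dec} holds in the Chow group is the torsion order. It divides $d!$ in the Fano range \cite{CL}, and is divisible by every positive integer up to $d-\log_2n$ \cite{Sch21}.

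These results all concern rational equivalence. Cohomological decompositions are known not to exist on very general cubic and quartic threefolds \cite{EGFS,Voi26}. Voisin \cite[\S\S1--2]{Voi26} points out that the corresponding statement does not seem to be known for Fano hypersurfaces of dimension at least $4$, and that it is unclear whether the methods above can give it. The deduction of Corollary~\ref{cor:maps} follows her argument for threefolds.

In large dimension, Theorem~\ref{thm:main} strengthens the conclusion of \cite{Hot,BBPZ} over $\bC$ and extends it from the prime $2$ to all primes $p\leq d/2$. The integer $n_0(p)$ is effective but very large, so for each $p$ finitely many Fano pairs $(d,n)$ with $d\geq 2p$ are not covered. We obtain nothing for cubics, for higher powers of $p$, or in positive characteristic.

\subsection{Overview of the proof}

\subsubsection{General machinery}
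We degenerate an open subset of $X$ to an open subset of a variety $Y=(\wt Z\times Q)/G$. Here $Q$ is a Fermat hypersurface of degree $p$ and dimension $2m$, the group $G=\mu_p^r$ acts diagonally on $Q$, and $\wt Z$ is an \'etale $G$-cover of a product $Z$ of $r$ curves of genus two.

A correspondence on $Y$ determines integers $n_0,\dots,n_{2m}$, which play the role of its multidegrees on $Q\times Q$. If it is nondominant, then $n_{2m}=0$. If it is the limit of a correspondence acting on $\rH^n(X)_{\prim}$ by the scalar $c$, then $n_m\equiv pc\pmod{p^2}$. The main step is the congruence
\[
n_k\equiv n_{k+p-1}\pmod{p^2},
\]
which holds when the characters of $G$ on the coordinates of $Q$ are sufficiently independent. The difficulty is that the correspondence need not lie over the diagonal of $Z$. We overcome it by letting the curves acquire nodes, which converts the relevant intersection numbers into those of $G$-stable subvarieties of $Q$.

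The congruence is modelled on Rost's degree formula \cite{Mer}, and its use resembles the linking of Tate summands in the motive of a quadric \cite{Vis}. Degenerating curves to detect a cup product goes back to Gabber \cite[Appendix]{CT}. Diagonal forms of higher degree were used for torsion orders in \cite{Sch21}, and specialization of open subsets appears in \cite{LS,LX}.

\subsubsection{Sketch of the construction}
Suppose that $Z$ is cut out birationally by quadrics $f_1,\dots,f_N$. A small perturbation of $\sum a_jf_j^p=0$ then degenerates to a Fermat bundle over $Z$ with coefficients $a_j$. The term $a_jf_j^p$ has degree greater than $2p$, but we arrange that it is congruent to a polynomial of degree $2p$ modulo $f_1,\dots,f_{j-1}$, and weight the terms accordingly. For $p=2$ this is the device of weighted products of $2\times2$ minors in \cite{BBPZ}. Each new equation needs a new coefficient, and a graph of large girth supplies enough independent ones.

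\subsection{Outline of the paper}
In \S\ref{sec:bundles} we define the bundles and show how they obstruct decompositions, assuming the degree formula. That formula is proved in \S\ref{sec:degree}. The degenerations are built in \S\ref{sec:construction}, and the proofs are completed in \S\ref{sec:conclusion}.

\subsection{Notation and conventions}
We work over $\bC$ with singular cohomology, and fix a prime $p$. Congruences between rational numbers are taken in $\bZ_{(p)}$. If $u$ is a rational function on a smooth variety whose divisor is divisible by $p^\nu$, then $(u)$ denotes its Kummer class in $\rH^1(-,\bZ/p^\nu)$.

\section{Admissible Fermat bundles}\label{sec:bundles}

\subsection{The definition}
Let $C_1,\dots,C_r$ be curves of genus two whose moduli point in $M_2^r$ lies on no proper subvariety defined over $\overline\bQ$. Choose $u_i\in\bC(C_i)$ which is not a $p$th power and whose divisor is divisible by $p$. Adjoining $u_i^{1/p}$ gives a connected \'etale $\mu_p$-cover $\wt C_i\to C_i$. Put
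\[
Z=\prod C_i,\qquad \wt Z=\prod\wt C_i,\qquad G=\mu_p^r .
\]
Let $s_0,\dots,s_N$ be distinct elements of $\bF_p^r$, viewed as characters of $G$. Let $G$ act on
\[
Q=\{w_0^p+\dots+w_N^p=0\}\subset\bP^N
\]
by scaling $w_j$ through $s_j$. The fixed points of $G$ in $\bP^N$ are the coordinate points, so there are none on $Q$. The quotient $Y=(\wt Z\times Q)/G$ is smooth and projective. The generic fiber of $\pi\colon Y\to Z$ is $\sum u^{s_j}w_j^p=0$, where $u^s$ is the monomial in $u_1,\dots,u_r$ given by an integer lift of $s$. We write $h$ for the hyperplane class of $Q$, and also for the class of the line bundle on $Y$ obtained from $\cO_Q(1)$ by descent.

\begin{definition}\label{def:adm}
The bundle $Y$ is \emph{admissible} if:
\begin{enumerate}
\item any $p+2$ or fewer of the $s_j$ are affinely independent over $\bF_p$;
\item $s_0=(0,\dots,0,1)$, and the last coordinate of each of $s_1,\dots,s_N$ is zero;
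\item $\dim Q=N-1=2m$, where $m$ is a positive multiple of $p-1$.
\end{enumerate}
\end{definition}

For the rest of this section and in \S\ref{sec:degree}, $Y$ is admissible, and $n=\dim Y=r+N-1$.

\begin{definition}\label{def:pres}
A \emph{presentation} of $Y$ consists of polynomials $F_0,\dots,F_N$ of degree at most $2p$ on $\bA^{n+1}$, an open set $U\subset\bA^{n+1}$, and a smooth morphism $(f_1,\dots,f_N)\colon U\to\bA^N$, such that:
\begin{enumerate}
\item the fiber over $0$ is identified with $Z^\circ=\prod C_i^\circ$, where $C_i^\circ\subset C_i$ is a dense open set on which $u_i$ is invertible;
\item for $1\leq j\leq N$ we have $F_j=a_jf_j^p+\sum_{i<j}b_{ji}f_i$ with $a_j,b_{ji}\in\cO(U)$;
\item on $Z^\circ$ we have $F_0=u^{s_0}$ and $a_j=u^{s_j}$.
\end{enumerate}
\end{definition}

\subsection{From presentations to hypersurfaces}
Let $X$ be a very general hypersurface of degree $d\geq4$ and dimension $n\geq3$. Every subgroup of finite index in the monodromy group acts irreducibly on $\rH^n(X,\bC)_{\prim}$ \cite{Bea}. So $\rH^n(X,\bQ)_{\prim}$ is a simple Hodge structure, and every $n$-cycle $\Gamma$ on $X\times X$ acts on it by a scalar $c(\Gamma)\in\bZ$.

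\begin{theorem}\label{thm:machine}
Suppose that an admissible bundle of dimension $n$ has a presentation. Let $X$ be a very general hypersurface of dimension $n$ and degree $d\geq2p$. Then $p$ divides $c(\Gamma)$ for every nondominant cycle $\Gamma$ on $X\times X$.
\end{theorem}

Let $Y^\circ\subset Y$ be the open set lying over $Z^\circ$ on which $w_0\neq0$. We reduce the theorem to a statement about $Y$ alone.

\begin{proposition}\label{prop:key}
There are classes $\xi,\xi'\in\rH_n(Y^\circ,\bZ)$ such that
\[
\Delta_Y\cdot(\xi\times\xi')\equiv-p,\qquad \Gamma\cdot(\xi\times\xi')\equiv0\pmod{p^2}
\]
for every nondominant cycle $\Gamma$ on $Y\times Y$.
\end{proposition}

\begin{proof}[Proof that Proposition~\ref{prop:key} implies Theorem~\ref{thm:machine}]
Put $c=c(\Gamma)$. The cycle $\Gamma$ spreads out to a family of nondominant cycles acting by $c$, defined over a finite cover of a dense open set $\Omega$ in the space of smooth hypersurfaces of degree $d$. Set $k_j=(p+1)^{N-j}$, and consider the hypersurfaces $X_\tau$ with affine equation
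\begin{equation}\label{eq:family}
\sum_{j=1}^N\tau^{-pk_j}F_j+F_0+\tau P=0 .
\end{equation}
We choose the polynomial $P$ of degree $d$ so that $X_1\in\Omega$.

Define $\cY\subset U\times\bA^N\times\bA^1$ by
\[
f_j=\tau^{k_j}w_j\quad(1\leq j\leq N),\qquad
\sum_ja_jw_j^p+\sum_{i<j}\tau^{k_i-pk_j}b_{ji}w_i+F_0+\tau P=0 .
\]
For $\tau\neq0$ the fiber $\cY_\tau$ is $X_\tau\cap U$. Since $k_i>pk_j$ for $i<j$, the fiber $\cY_0$ is $Y^\circ$. The first $N$ equations define a scheme smooth over $\bA^N\times\bA^1$, and the last one cuts out a smooth divisor in its fiber $Z^\circ\times\bA^N$ over $\tau=0$. So $\cY\to\bA^1$ is smooth along $\cY_0$, and we replace $\cY$ by the locus where it is smooth.

Pull back along a branched cover $(B,0)\to(\bA^1,0)$, with $B$ a smooth curve, so that the family of cycles $\Gamma_t$ is defined over $B\setminus\{0\}$. Take its closure in $\cY_B\times_B\cY_B$ and intersect with the fiber over $0$. This gives an $n$-cycle $\Gamma_0$ on $Y^\circ\times Y^\circ$. It is nondominant, because the first projection of the family lies in a divisor of $\cY_B$ all of whose components dominate $B$.

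By smoothness, compact cycles representing $\xi,\xi'$ deform to cycles $\xi_t,\xi'_t$ in nearby fibers. These lie in the affine part of $X_t$, so their classes are primitive. Intersection numbers are constant in the family, and hence
\[
\Gamma_0\cdot(\xi\times\xi')=\Gamma_t\cdot(\xi_t\times\xi'_t)=c\,\Delta_{X_t}\cdot(\xi_t\times\xi_t')=c\,\Delta_Y\cdot(\xi\times\xi').
\]
Applying Proposition~\ref{prop:key} to the closure of $\Gamma_0$ gives $pc\equiv0\pmod{p^2}$.
\end{proof}

\subsection{Reduction to a degree formula}
Let
\[
A=\rH^1(C_1,\bZ)\otimes\dots\otimes\rH^1(C_r,\bZ)\subset\rH^r(Z,\bZ).
\]

\begin{lemma}\label{lem:scalar}
Every map $A_\bQ\to\rH^{r+2k}(Y,\bQ)$ induced by an algebraic correspondence is a rational multiple of $a\mapsto\pi^*a\cdot h^k$.
\end{lemma}

\begin{proof}
Vary the covers $\wt C_i\to C_i$ independently, each in a family dominating $M_2$. The correspondence spreads out, so the map commutes with a subgroup of finite index in the product of the monodromy groups. Such a subgroup is Zariski dense in $\mathrm{Sp}_4^r$ when acting on the $\rH^1(C_i)$. Thus $A_\bC$ is an irreducible representation of dimension $4^r$.

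Now $\rH^*(Y,\bC)=(\rH^*(\wt Z)\otimes\rH^*(Q))^G$ is a direct sum of representations $V_1\otimes\dots\otimes V_r$, where $V_i$ is a $\mu_p$-eigenspace in a cohomology group of $\wt C_i$. These eigenspaces have dimension at most $2$, except for $\rH^1(C_i)$. So the image lies in $A_\bC\otimes\rH^*(Q)^G$.

By Definition~\ref{def:adm}(2), the last factor of $G$ scales only $w_0$, and the quotient of $Q$ by it is $\bP^{2m}$. Hence $\rH^*(Q,\bC)^G$ is spanned by the powers of $h$. We conclude by Schur's lemma.
\end{proof}

Let $W$ be smooth and projective of pure dimension $r+j$, with two morphisms $f,f'\colon W\to Z$. Let $\theta\in\rH^{2j}(W,\bQ)$ be algebraic. By the case $k=0$ of the lemma, the map $b\mapsto f_*(\theta\cdot f'^*b)$ is multiplication by a scalar on $A_\bQ$. We denote this scalar by $\langle\theta\rangle$, so that
\begin{equation}\label{eq:bracket}
\int_W\theta\cdot f^*a\cdot f'^*b=\langle\theta\rangle\int_Za\cdot b\qquad(a,b\in A).
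\end{equation}
It is an integer if $\theta$ is integral, and it does not change when $f$ and $f'$ are interchanged.

\begin{theorem}[Degree formula]\label{thm:degree}
Let $W$ be smooth and projective of pure dimension $r+p-1$, with morphisms $f\colon W\to Z$ and $g\colon W\to Y$. Put $f'=\pi\circ g$. Then
\[
\langle g^*h^{p-1}\rangle\equiv p\,\langle\td_{p-1}(W)\rangle\pmod{p^2}.
\]
\end{theorem}

The right-hand side depends only on the unordered pair $\{f,f'\}$. We will use this twice on the same variety.

\begin{proof}[Proof that Theorem~\ref{thm:degree} implies Proposition~\ref{prop:key}]
We first construct the classes. The cover $\wt C_i\to C_i$ is trivial on the complement of a nonseparating simple closed curve. Since the genus is two, it is therefore trivial over a handle. Choose two loops in this handle that meet transversally in one point and lie in $C_i^\circ$, and lift them to the same sheet. Taking products gives $r$-dimensional tori $\gamma,\gamma'\subset\wt Z$. They meet transversally in one point, and $\gamma$ is disjoint from all other $G$-translates of $\gamma'$.

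For $x\in\rH_{2m}(Q,\bZ)=\rH^{2m}(Q,\bZ)$, let $\xi(x)$ and $\xi'(x)$ be the images of $\gamma\times x$ and $\gamma'\times x$ in $\rH_n(Y,\bZ)$. With suitable orientations,
\[
\Delta_Y\cdot(\xi(x)\times\xi'(y))=x\cdot y .
\]
The classes $\xi(h^m)$ and $\xi'(h^m)$ are Poincar\'e dual to $\pi^*a\cdot h^m$ and $\pi^*b\cdot h^m$, for some $a,b\in A$ with $\int ab=\pm1$.

Let $\Pi$ be the class of an $m$-plane in $Q$, and put $y=p\Pi-h^m$. Then
\[
y\cdot h^m=0,\qquad y^2=p^2\Pi^2-p .
\]
By the Gysin sequence and the Lefschetz hyperplane theorem, $y$ comes from the homology of $Q\setminus\{w_0=0\}$. So $\xi(y)$ and $\xi'(y)$ come from classes $\xi,\xi'$ on $Y^\circ$, and these satisfy the first congruence.

For the second, we may assume that $\Gamma$ is irreducible. Let $\Gamma'$ be a resolution, with projections $g_1,g_2$ to $Y$, and put $h_i=g_i^*h$. Using the two maps $\pi g_1,\pi g_2$ to $Z$, define
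\[
n_k=\langle h_1^kh_2^{2m-k}\rangle\qquad(0\leq k\leq2m).
\]

\emph{Step 1: $n_{2m}=0$.} In \eqref{eq:bracket}, take for $b$ a nonzero holomorphic $r$-form and take $a=\bar b$, so that $\int ab\neq0$. The class $\pi^*a\cdot h^{2m}$ is represented by a form of type $(2m,n)$. Its pullback by $g_1$ vanishes, since $g_1$ has rank less than $n$ everywhere.

\emph{Step 2: $n_k\equiv n_{k+p-1}\pmod{p^2}$.} Choose a sum $L$ of divisors pulled back from the $C_i$ such that $h+\pi^*L$ is base point free. Cut $\Gamma'$ by $k$ general members of this system pulled back by $g_1$, and by $2m-k-(p-1)$ general members pulled back by $g_2$. The result $W$ is smooth of pure dimension $r+p-1$, or empty. Since $L\cdot A=0$, on $W$ we have
\[
\langle h_1^{p-1}\rangle=n_{k+p-1},\qquad\langle h_2^{p-1}\rangle=n_k .
\]
Apply Theorem~\ref{thm:degree} to $(f,g)=(\pi g_2,g_1)$ and to $(f,g)=(\pi g_1,g_2)$. Both numbers are then congruent to $p\langle\td_{p-1}(W)\rangle$.

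As $p-1$ divides $m$, Steps 1 and 2 give $n_m\equiv0\pmod{p^2}$.

\emph{Step 3.} Consider the integral bilinear form $\beta(x,x')=\Gamma\cdot(\xi(x)\times\xi'(x'))$ on $\rH^{2m}(Q,\bZ)$. We have $\beta(h^m,h^m)=n_m$. By Lemma~\ref{lem:scalar}, $\Gamma$ sends $\xi(h^m)$ to a multiple of itself, so $\beta(h^m,y)$ is a multiple of $h^m\cdot y=0$. The same argument for the transpose of $\Gamma$ gives $\beta(y,h^m)=0$. Therefore
\[
p^2\beta(\Pi,\Pi)=\beta(h^m+y,h^m+y)=n_m+\beta(y,y),
\]
and $\Gamma\cdot(\xi\times\xi')=\beta(y,y)\equiv0\pmod{p^2}$.
\end{proof}

\section{The degree formula}\label{sec:degree}

We first prove an analogue of Theorem~\ref{thm:degree} for $G$-stable subvarieties of $Q$, and then reduce to it.

\subsection{Stable subvarieties}
Let $V$ be a quasi-projective scheme with an action of $G$. Call a reduced $G$-stable closed subscheme \emph{$G$-irreducible} if $G$ permutes its components transitively. In the ordinary Grothendieck group of coherent sheaves on $V$, let $\Fil_k(V)$ be the subgroup generated by the classes $[\cO_\Sigma]$ with $\Sigma$ $G$-irreducible of dimension at most $k$.

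\begin{lemma}\label{lem:fil}
The class of an equivariant coherent sheaf of dimension at most $k$ lies in $\Fil_k(V)$. Modulo $\Fil_{k-1}(V)$ it depends only on the associated $k$-cycle.
\end{lemma}

\begin{proof}
By d\'evissage and induction on $k$, it suffices to treat a sheaf on a $G$-irreducible $\Sigma$. The total ring of fractions of $\Sigma$ is graded by the characters of $G$, and its nonzero homogeneous elements are invertible. So graded modules over it are free. Thus the sheaf is generically isomorphic, equivariantly, to a sum of twists of $\cO_\Sigma$ by characters. The two classes differ by classes of equivariant sheaves of smaller dimension.
\end{proof}

It follows that $\Fil_k$ is preserved by equivariant proper pushforward and by tensor product with an equivariant line bundle $L$. Multiplication by $1-[L]$ sends $\Fil_k(V)$ to $\Fil_{k-1}(V)$. If $E$ is a $G$-stable effective Cartier divisor on a variety containing $V$, derived tensor product with $\cO_E$ sends $\Fil_k(V)$ to $\Fil_{k-1}(V\cap E)$.

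For $\cK\in\Fil_{p-1}(Q)$, let $\deg\cK$ be the degree of its $(p-1)$-dimensional cycle. This is the $(p-1)$st finite difference of the Hilbert polynomial $k\mapsto\chi(\cK(k))$.

\begin{proposition}\label{prop:stable}
For $\cK\in\Fil_{p-1}(Q)$ we have $\deg\cK\equiv p\,\chi(\cK)\pmod{p^2}$.
\end{proposition}

\begin{proof}
Take $\cK=[\cO_\Sigma]$ with $\Sigma$ $G$-irreducible of dimension $j\leq p-1$, and use induction on $j$. Let $\Sigma'\to\Sigma$ be an equivariant resolution. By Lemma~\ref{lem:fil} and induction, $\chi(\cO_{\Sigma'})\equiv\chi(\cO_\Sigma)\pmod p$. Let $H\subset G$ be the subgroup acting trivially on $\Sigma$, and write $|G/H|=p^c$. Since $G$ is abelian, $G/H$ acts generically freely.

We claim that every Chern number of $\Sigma'$ lies in both $p\bZ$ and $p^{c-j}\bZ$; compare \cite{KZ}. The tangent bundle has an invariant complete flag over a dense open set. So after an equivariant projective birational modification $\Sigma''\to\Sigma'$, it is filtered by $G/H$-equivariant line bundles. It suffices to treat an intersection number $L_1\cdots L_j$ of such bundles.

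This number is the Euler characteristic of $\prod(1-[L_i^{-1}])\in\Fil_0(\Sigma'')$. It is divisible by $p$, because $G$ has no fixed points. Moreover, stabilizers act trivially on the fibers of $L_i^{\otimes p}$, so this bundle descends to $\Sigma''/G$. Hence $p^c$ divides $p^jL_1\cdots L_j$, which proves the claim. Descending $\cO(p)$ shows in the same way that $h^j\cdot\Sigma\in p^{c-j}\bZ$.

The denominator of $\td_j$ is prime to $p$ for $j<p-1$, and is divisible by $p$ exactly once for $j=p-1$. If $j<p-1$, then $p$ divides $\chi(\cO_{\Sigma'})$ and $\deg\cK=0$, as required. If $j=p-1$ and $c\geq p+1$, then $p$ divides $\chi(\cO_{\Sigma'})$ and $p^2$ divides $\deg\cK$.

Finally, suppose that $j=p-1$ and $c\leq p$. A component of $\Sigma$ lies in the projectivization of an eigenspace of $H$. The characters $s_i$ occurring in this eigenspace lie in an affine space of dimension $c$. By Definition~\ref{def:adm}(1) there are at most $c+1\leq p+1$ of them. Comparing dimensions, we see that $\Sigma$ is the Fermat hypersurface of degree $p$ in a coordinate subspace $\bP^p$. Then $\deg\cK=p$ and $\chi(\cK)=1$.
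\end{proof}

\subsection{Two determinant identities}
Put $\rho=r+1$. In this subsection and the next, matrix indices run from $0$ to $r$.

Let $U_0,\dots,U_r$ be open subsets of a space $\cW$. Composing the connecting homomorphisms for the $\rho$ closed sets $\cW\setminus U_k$ gives a map
\[
\partial\colon\rH^q\Big(\bigcap U_k\Big)\longrightarrow\rH^{q+\rho}\Big(\cW,\bigcup U_k\Big).
\]
It is natural for pullback and linear over $\rH^*(\cW)$. It is defined for any complex of sheaves, so it also commutes with proper pushforward between complex manifolds when the $U_k$ are pulled back from the target.

\begin{lemma}\label{lem:residue}
Let $\cW$ be a smooth variety, let the $U_k$ be Zariski open, and let $v_0,\dots,v_r$ be rational functions with
\[
\operatorname{div}(v_i)=\sum_kE_{ik}+p^\nu D_i,
\]
where each $E_{ik}$ is an effective divisor disjoint from $U_k$. Regard $[E_{ik}]$ as a class in $\rH^2(\cW,U_k)$. Then, with coefficients in $\bZ/p^\nu$,
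\[
\partial\big((v_0)\cdots(v_r)\big)=\pm\det\big([E_{ik}]\big).
\]
\end{lemma}

\begin{proof}
The bundles $\cO(E_{ik})$ and $\cO(D_i)$, together with the trivializations given by the $v_i$, define a torsor under the torus
\[
\mathbf T=\Big\{(\lambda_{ik},\lambda_i'):\ \lambda_i'^{\,p^\nu}\prod\nolimits_k\lambda_{ik}=1\text{ for all }i\Big\}.
\]
The canonical sections of the $\cO(E_{ik})$ lift its classifying map to the vector bundle over $B\mathbf T$ with fiber $\bC^{\rho\times\rho}$, where $\lambda_{ik}$ scales the coordinate $\varphi_{ik}$. Both sides of the formula are pulled back from this bundle, with $U_k$ replaced by the set where $\prod_i\varphi_{ik}\neq0$.

In the fiber $\bC^{\rho\times\rho}$, the complement of $\bigcup U_k$ has codimension $\rho$. So the pair has no cohomology below degree $2\rho$, and restriction to the fiber is injective in degree $2\rho$. On the fiber, $(v_i)$ becomes $\pm\sum_k(\varphi_{ik})$, and $\partial$ is the tensor product of the connecting maps of the $\rho$ pairs $(\bC^\rho,(\bC^*)^\rho)$. It kills a product $\prod_i(\varphi_{i,k(i)})$ unless every $k$ occurs. The remaining terms give the determinant.
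\end{proof}

In the power series ring $\bQ[[X_{ik}]]$, let $I_k$ be the ideal generated by $X_{0k},\dots,X_{rk}$, and put $I=I_0\cdots I_r$. Let $J$ be the ideal generated by the row sums $\sigma_i=\sum_kX_{ik}$.

\begin{lemma}\label{lem:det}
Put $M_{ik}=\exp(-X_{i0}-\dots-X_{i,k-1})\,(1-\exp(-X_{ik}))$. Then
\[
\det(M_{ik})\equiv\det(X_{ik})\pmod{JI}.
\]
\end{lemma}

\begin{proof}
Consider a matrix whose $k$th column has entries in $I_k$ for each $k$, and whose row sums lie in $J$. We claim that if one row has sum zero, then the determinant lies in $JI$.

Working one monomial at a time, write that row as a sum of rows with only two nonzero entries, $\mu$ in some column $k$ and $-\mu$ in some column $l$. Here $\mu\in I_k\cap I_l=I_kI_l$. For such a row, add all other columns to column $k$. That column now has entries in $J$, and the row has the single nonzero entry $-\mu$. Expanding along the row proves the claim.

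The $i$th row of $M$ has sum $1-\exp(-\sigma_i)=\varepsilon_i\sigma_i$, where $\varepsilon_i\equiv1\pmod J$. By the claim we may replace it by $(\varepsilon_iX_{ik})_k$ without changing the determinant modulo $JI$. Doing so for each row gives $\det M\equiv(\prod\varepsilon_i)\det X\equiv\det X$.
\end{proof}

\subsection{Localization}

\begin{proposition}\label{prop:local}
Let $W$ be smooth and projective of pure dimension $r+j$, with morphisms $f\colon W\to Z$ and $g\colon W\to Y$, and put $f'=\pi\circ g$. For every $\nu_0\geq1$ there is a class $\cK\in\Fil_j(Q)$ such that
\[
\chi(\cK(k))\equiv\big\langle[\td(W)\exp(k\,g^*h)]_j\big\rangle\pmod{p^{\nu_0}}\qquad\text{for all }k\in\bZ .
\]
Here $[\,\cdot\,]_j$ denotes the component in $\rH^{2j}$.
\end{proposition}

\begin{proof}
We may assume that $W$ is connected. We may also assume that each component $W\to C_i$ of $f'$ is nonconstant, since otherwise $f'^*A=0$ and we can take $\cK=0$.

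Fix a large integer $\nu$. After multiplying $u_i$ by a $p$th power, we may assume that its divisor is divisible by $p^{\nu+1}$. Then $v_i=u_i^{1/p}$ is a semi-invariant function on $\wt C_i$ whose divisor is divisible by $p^\nu$, and its norm is $\pm u_i$. Put
\[
\alpha=(u_1)\cdots(u_r)\in A/p^\nu A .
\]
Let $\wt W\to W$ be the pullback of $\wt Z\to Z$ along $f'$. The map $g$ lifts to an equivariant map $\wt W\to\wt Z\times Q$. Let $\tilde f\colon\wt W\to Z$ be the $G$-invariant map induced by $f$. For an integral algebraic class $\theta\in\rH^{2j}(W)$, the projection formula gives
\begin{equation}\label{eq:trace}
\tilde f_*\big(\theta\cdot(v_1)\cdots(v_r)\big)=f_*(\theta\cdot f'^*\alpha)=\langle\theta\rangle\,\alpha\quad\text{in }\rH^r(Z,\bZ/p^\nu).
\end{equation}
We will use only classes $\theta$ that are polynomials in $g^*h$ and the Chern classes of $W$.

\emph{Step 1: degenerating the curves.} Spread out all these data in smooth families over an irreducible base. Equation~\eqref{eq:trace} then holds on every fiber, with the same integer $\langle\theta\rangle$.

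By the genericity of the $C_i$, the base dominates $R^r$. Here $R$ is the moduli space of curves of genus two with a nonzero class in $\rH^1(-,\bZ/p)$. It is irreducible because $\mathrm{Sp}_4(\bF_p)$ is transitive on nonzero vectors. The normalization of $\overline M_2$ in $R$ has a point at which the curve has one node and the class is nonzero on the vanishing cycle.

We may therefore find a smooth pointed curve $(B,0)$, with a map from $B\setminus\{0\}$ to the base, along which all $r$ curves tend to this point. After a finite base change they have stable models over $B$. Let $t$ be a local parameter at $0$. The node of the $i$th model is \'etale locally given by $y_iy_i'=t^{k_i}$ with $k_i\geq1$. On its vanishing cycle $\delta_i$, the class $(u_i)$ takes a value prime to $p$.

The substitution
\[
t=x_0x_1\cdots x_r,\qquad y_i=x_i,\qquad y_i'=t^{k_i}/x_i\qquad(1\leq i\leq r)
\]
defines a morphism from an \'etale neighborhood $(V,o)$ of $0\in\bA^\rho$ to the fiber product of the stable models. It is \'etale on $V^*=\{t\neq0\}$. Shrink $V$ so that $o$ is the only common zero of the $x_k$. A small torus $\{|x_0|=\dots=|x_r|=\epsilon\}$ fibers over a circle by $t$, and its fibers are the cycles $\delta_1\times\dots\times\delta_r$ in the nearby varieties $Z_t$.

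Let $\cW^*\to V^*$ be the pullback of the family of maps $\tilde f$. By equivariant resolution of singularities, $\cW^*$ is dense in a smooth $G$-variety $\cW$ of pure dimension $\rho+j$, with an invariant projective morphism $\phi\colon\cW\to V$ and an equivariant morphism $\cW\to Q$. The fiber $\cW_o=\phi^{-1}(o)$ is projective. Put $U_k=\phi^{-1}\{x_k\neq0\}$.

\emph{Step 2: a formula for $\langle\theta\rangle$.} Put $v_0=t$. For $i\geq1$, multiply $v_i$ by a high power of $t^{p^\nu}$, so that it has no pole along a component of $\{t=0\}$. This does not change its Kummer class on $\cW^*$. Write
\[
\operatorname{div}(v_i)=\sum_kE_{ik}+p^\nu D_i ,
\]
where $E_{ik}$ collects the components on which $x_k$ is the first of $x_0,\dots,x_r$ to vanish. The $E_{ik}$ are effective and $G$-stable. The class $\det([E_{ik}])$ has support in the compact set $\cW_o$.

Let $\theta\in\rH^{2j}(\cW,\bZ)$ be an integer polynomial in $h$ and the Chern classes of $\cW$. For each fixed $t\neq0$, it restricts to the pullback of the same polynomial on $W_t$. By Lemma~\ref{lem:residue} and the compatibility of $\partial$ with $\phi_*$,
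\[
\int_\cW\det([E_{ik}])\,\theta\equiv\pm\,\partial\Big((t)\cdot\phi_*\big(\theta\cdot(v_1)\cdots(v_r)\big)\Big)
\]
in $\rH^{2\rho}(V,V\setminus\{o\};\bZ/p^\nu)=\bZ/p^\nu$. On $V$, the map $\partial$ is evaluation on the small torus, up to sign. The factor $(t)$ reduces this to evaluation on $\delta_1\times\dots\times\delta_r$. So \eqref{eq:trace} gives
\begin{equation}\label{eq:detformula}
\int_\cW\det([E_{ik}])\,\theta\equiv\eta\,\langle\theta\rangle\pmod{p^\nu},
\end{equation}
where $\eta=\pm\alpha(\delta_1\times\dots\times\delta_r)$ is a unit modulo $p$ that does not depend on $\theta$.

\emph{Step 3: the class $\cK$.} Using derived tensor products, form
\[
\cK'=\det\Big(\big[\cO_{E_{ik}}(-E_{i0}-\dots-E_{i,k-1})\big]\Big).
\]
Each term has one factor from each column. By the remarks after Lemma~\ref{lem:fil}, it follows that $\cK'\in\Fil_j(\cW_o)$.

Substituting $[E_{ik}]$ for $X_{ik}$, and taking cup products with supports, maps the ideal $I$ to $\rH^*(\cW,\cW\setminus\cW_o;\bQ)$. The localized Chern character of $\cK'$ is the image of $\det(M_{ik})$. Each row sum $\sigma_i$ acts as multiplication by $-p^\nu[D_i]$.

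Now apply Riemann--Roch for complexes with proper support \cite[Chapter~18]{Ful}, then Lemma~\ref{lem:det}, and then \eqref{eq:detformula}. We obtain
\begin{align*}
\chi(\cK'(k))&=\int_\cW\operatorname{ch}(\cK')\td(\cW)\exp(kh)\\
&\equiv\int_\cW\det([E_{il}])\,[\td(\cW)\exp(kh)]_j\\
&\equiv\eta\,\big\langle[\td(W)\exp(k\,g^*h)]_j\big\rangle\pmod{p^{\nu-\nu_1}}.
\end{align*}
Here $\nu_1$ accounts for the denominators of the universal power series involved, in degrees at most $\rho+j$. It depends only on $p$, $r$ and $j$.

Take $\nu\geq\nu_0+\nu_1$. Let $\cK$ be the pushforward of $\cK'$ to $Q$, multiplied by an inverse of $\eta$ modulo $p^\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:degree}}
Apply Proposition~\ref{prop:local} with $j=p-1$ and $\nu_0=2$. Setting $k=0$ gives $\chi(\cK)\equiv\langle\td_{p-1}(W)\rangle$ modulo $p^2$. Taking the $(p-1)$st finite difference in $k$ gives $\deg\cK\equiv\langle g^*h^{p-1}\rangle$ modulo $p^2$. The theorem now follows from Proposition~\ref{prop:stable}.\qed

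\section{The construction}\label{sec:construction}

\begin{theorem}\label{thm:construction}
For all sufficiently large $n$, there is an admissible bundle of dimension $n$ that has a presentation.
\end{theorem}

In this section, implied constants depend only on $p$.

\subsection{Setup}
The characters $s_j$ will be drawn from two sources. Both come from standard greedy arguments.

\begin{lemma}\label{lem:supply}
For large $n$ there exist:
\begin{enumerate}
\item a connected graph $\cG$ with at least $n$ edges, with $M=O(n^{(p+2)/(p+3)})$ vertices, and with no cycle of length at most $p+2$;
\item an integer $\ell=O(\log n)$ and a set $\Lambda\subset\{0,1\}^\ell\subset\bF_p^\ell$ of size $n$, containing $0$ and the standard basis, any $p+2$ elements of which are affinely independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a large $M$, let $D=\lfloor(M/2)^{1/(p+2)}\rfloor$. Take a maximal graph on $M$ vertices with degrees at most $D$ and no cycle of length at most $p+2$. Any two vertices of degree less than $D$ are at distance at most $p+1$, so there are at most $D^{p+2}\leq M/2$ of them. Hence there are at least $MD/4$ edges. We can connect the components without creating cycles. Choose $M$ minimal with $MD/4\geq n$.

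(2) Let $\ell$ be minimal with $2^\ell>(pn)^{p+1}$, and start from $0$ and the standard basis. While fewer than $n$ vectors have been chosen, the affine spans of $p+1$ of them do not cover $\{0,1\}^\ell$. So we can add another vector.
\end{proof}

Choose $r$ with
\[
\ell M<r\leq\ell M+2(p-1),\qquad r\equiv n\pmod{2(p-1)},
\]
and put $N=n+1-r$. Take $C_i$ and $u_i$ as in \S\ref{sec:bundles}. Every divisor class of degree zero on $C_i$ is a difference of effective divisors of degree two, so we may assume that $u_i$ has degree at most $2p$. Choose a function $u_i'$ of degree $5$ with $\bC(C_i)=\bC(u_i,u_i')$. Then $C_i$ is birational to a plane curve $\Phi_i(u_i,u_i')=0$ of degree at most $2p+5$.

Number the vertices of $\cG$ from $1$ to $M$ so that each vertex $k\geq2$ is joined to an earlier one by an edge $\epsilon_k$. Give the first $\ell M$ of the $u_i$ the names
\[
t_a\quad(1\leq a\leq\ell),\qquad z_{a,k}\quad(1\leq a\leq\ell,\ 2\leq k\leq M),
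\]
and put $z_{a,1}=1$. An \emph{$a$-edge} is a monomial $z_{a,k}z_{a,k'}$, where $\{k,k'\}$ is an edge of $\cG$. For $\lambda\in\Lambda$ put $t^\lambda=\prod t_a^{\lambda_a}$. Each coefficient $a_j$ will be either an $a$-edge for some $a$ or a monomial $t^\lambda$, and none will be used twice.

\subsection{Adjoining a product}
We start with the affine space with coordinates $u_1,u_1',\dots,u_r,u_r'$, regarded for now as independent variables. We will adjoin further coordinates one at a time. Each comes with a relation $f_j$ which, together with the earlier relations, sets it equal to a monomial in the initial variables.

A monomial $x$ is \emph{available} if it is $1$ or the value of a coordinate. We then write $[x]$ for $1$ or for such a coordinate.

\begin{lemma}\label{lem:product}
Suppose that $x,y,b,b',bx,b'x$ are available. Adjoin a coordinate $q$ with the relation $f=q-[x][y]$. Then there is a polynomial $F$ of degree at most $2p$ with $F\equiv bb'f^p$ modulo the earlier relations.
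\end{lemma}

\begin{proof}
Take $F=\big([b]q-[bx][y]\big)\big([b']q-[b'x][y]\big)f^{p-2}$.
\end{proof}

We say that this step makes $xy$ available \emph{with coefficient} $bb'$.

\subsection{Proof of Theorem~\ref{thm:construction}}

\emph{Step 1: multiplication by the $t_a$.} Call $t_a$ \emph{ready} if $t_az_{a,k}$ is available for every $k$. In that case Lemma~\ref{lem:product}, with $x=t_a$, multiplies any available monomial by $t_a$. Any unused $a$-edge can serve as the coefficient.

We make $t_1,\dots,t_\ell$ ready in turn, beginning each time with $t_az_{a,2}$. For $a=1$, make it available with coefficient $1$. For $a>1$, first multiply $z_{a,2}$ by $t_{a-1}$, which is ready. Then apply Lemma~\ref{lem:product} with
\[
x=z_{a,2},\qquad y=t_a,\qquad b=t_{a-1},\qquad b'=1 .
\]
This makes $t_az_{a,2}$ available with coefficient $t_{a-1}$.

Next, for $k=3,\dots,M$, make $t_az_{a,k}$ available, using $x=t_a$ and the $a$-edge given by $\epsilon_{k-1}$ as coefficient. This is allowed because both ends of $\epsilon_{k-1}$ precede $k$.

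\emph{Step 2: the curves.} For each $i$, go through the monomials in $u_i,u_i'$ of degrees $2,\dots,2p+5$, in order of degree. Write the current one as $xy$ with $x$ and $y$ available, and choose an unused $\lambda\in\Lambda$. At most $2\ell$ multiplications by the $t_a$ make $t^\lambda$ and $t^\lambda x$ available. Lemma~\ref{lem:product} then makes $xy$ available with coefficient $t^\lambda$.

Now $\Phi_i$ is congruent to a polynomial $f$ of degree one in the coordinates. Make one more unused $t^\lambda$ available. Then impose the relation $f$ without adjoining a coordinate, and take $F=[t^\lambda]f^p$.

\emph{Step 3: the dimension.} So far we have imposed $O(\ell r)=O(\ell^2M)=o(n)$ relations. For large $n$ this is less than $N$. Perform further multiplications by $t_1$ until there are exactly $N$ relations. Since $N\leq n$, we never run out of $a$-edges or of elements of $\Lambda$.

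All but $r$ of the relations come with a new coordinate. So the number of coordinates is $2r+(N-r)=n+1$. Finally, put $F_0=u_r$.

\emph{Step 4: verification.} The scheme $\{f_1=\dots=f_N=0\}$ is isomorphic to $\prod\{\Phi_i=0\}$. Let $C_i^\circ$ be the part of the $i$th plane curve where $u_i\,\partial\Phi_i/\partial u_i'\neq0$. The product $Z^\circ$ is smooth of codimension $N$, so $(f_1,\dots,f_N)$ is smooth along it. Take for $U$ the open set where this morphism is smooth and all the functions $u_i\,\partial\Phi_i/\partial u_i'$ are nonzero. Let $s_0,\dots,s_N\in\bF_p^r$ be the exponents of $F_0,a_1,\dots,a_N$. These are distinct, and the conditions of Definition~\ref{def:pres} hold by construction.

It remains to check Definition~\ref{def:adm}. Condition (2) holds because $r>\ell M$. Condition (3) holds because $N-1=n-r$ is a positive multiple of $2(p-1)$.

For (1), consider a nontrivial affine relation among at most $p+2$ of the $s_j$. The last coordinate shows that $s_0$ does not occur in it. For each $a$, the $a$-edges that occur form a forest. If this forest were nonempty, it would have a leaf $k\neq1$, and the variable $z_{a,k}$ would appear in exactly one term of the relation. That is impossible. So only elements of $\Lambda$ occur, contrary to Lemma~\ref{lem:supply}(2).\qed

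\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $n_0(p)$ so that Theorem~\ref{thm:construction} holds for all $n\geq n_0(p)$. The cycle $X\times z$ acts as zero on $\rH^n(X,\bQ)_{\prim}$. So \eqref{eq:dec} gives $e=c(\Gamma)$, which is divisible by $p$ by Theorem~\ref{thm:machine}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
Let $e$ be the degree of the map, and let $\Theta\subset X'\times X$ be the closure of its graph. Over a dense open subset of $X$, the composite $\Theta\circ{}^t\Theta$ agrees with $e\Delta_X$. So it is rationally equivalent to $e\Delta_X+\Gamma$ with $\Gamma$ nondominant.

The composite therefore acts on $\rH^n(X,\bQ)_{\prim}$ by $e+c(\Gamma)$. This integer is prime to $p$ by Theorems~\ref{thm:machine} and~\ref{thm:construction}, and in particular it is nonzero. Hence ${}^t\Theta$ induces an injective morphism of Hodge structures $\rH^n(X,\bQ)_{\prim}\to\rH^n(X',\bQ)$.
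\end{proof}

\end{document}
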